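\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{question}[theo]{Question}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\F}{\mathbf F}
\newcommand{\C}{\mathbf C}
\newcommand{\car}{\mathcal C}
\newcommand{\calo}{\mathcal O}
\newcommand{\calq}{\mathcal Q}
\newcommand{\ov}{\overline}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\pr}{pr}

\title{The Fermat quotients with torsion Ceresa cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective connected complex curve of genus $g\geq 2$, with Jacobian $J$. A divisor $e$ of degree 1 on $X$ defines an embedding $\iota:X\to J$, and hence the \emph{Ceresa cycle}
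$$\kappa_e(X)=\iota_*[X]-[-1]_*\iota_*[X]\in CH_1(J).$$
This cycle is homologically trivial, and its class modulo algebraic equivalence does not depend on $e$. The class vanishes if $X$ is hyperelliptic, whereas by Ceresa's theorem \cite{ceresa} it is nonzero for a very general curve of genus at least 3.

It is much harder to decide what happens for a given curve. The traditional testing ground is provided by the \emph{Fermat quotients}. By this we mean the quotients of the Fermat curves $F_N:\,x^N+y^N=1$ by arbitrary subgroups of $\mu_N\times\mu_N$, or equivalently the abelian covers of $\mathbf P^1$ unramified outside $0,1,\infty$. They include the curves $w^N=t^a(1-t)^b$.

\begin{question}\label{question}
For which Fermat quotients is the Ceresa cycle torsion modulo algebraic equivalence?
\end{question}

B.~Harris \cite{harris} showed that the cycle is algebraically nontrivial for $F_4$, and Bloch \cite{bloch84} that it has infinite order. Kimura \cite{kimura} proved the latter for the Klein quartic, a quotient of $F_7$. Otsubo \cite{otsubo} and Tadokoro \cite{tadokoro} expressed Abel--Jacobi invariants by hypergeometric values. This gives nontriviality for $F_N$ with $4\leq N\leq 1000$ by numerical computation, but infinite order only under an unproved irrationality statement. Modulo \emph{rational} equivalence, infinite families of non-torsion cycles were found by Eskandari and Murty \cite{em} and by Nemoto \cite{nemoto}.

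In the other direction, Beauville and Schoen \cite{bs} discovered that the non-hyperelliptic curve $y^3=x^4+x$, a quotient of $F_9$, has torsion Ceresa cycle modulo algebraic equivalence. Experimenting with cyclic Fermat quotients, Lilienfeldt and Shnidman \cite{lish} found two more curves with torsion Abel--Jacobi invariant, of degrees 12 and 15. All three are covered by a vanishing criterion of Laga and Shnidman \cite{lash}. So the answer to Question \ref{question} is sensitive to the small prime factors of $N$, and it was not clear how many exceptions to expect.

We answer the question completely: there are no further exceptions.

\begin{theo}\label{main}
For a Fermat quotient $X$ of genus at least $2$ the following are equivalent.

a) The Ceresa cycle of $X$ is torsion modulo algebraic equivalence.

b) For a suitable $e$ the cycle $\kappa_e(X)$ is torsion in $CH_1(J)$.

c) The curve $X$ is hyperelliptic, or isomorphic to one of
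$$y^3=x^4+x,\qquad y^3=x^4+1,\qquad y^3=x^5+1.$$
\end{theo}

The new implication is $a)\Rightarrow c)$. It rests on a criterion which applies to general curves over number fields. Let $\omega,\omega'$ be regular differentials on a smooth projective curve in characteristic $p$, both exact in the function field. Write $\omega=df$ and put
$$\{\omega,\omega'\}=\car(f\omega'),$$
where $\car$ is the Cartier operator. We shall see that this is a regular differential independent of the choice of $f$. It may be viewed as a characteristic $p$ counterpart of the iterated integrals used by Harris.

\begin{theo}\label{crit}
Let $X$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $K$, with a point $e\in X(K)$, and let $p$ be a prime. Assume that:

(i) some $\sigma\in\Gal(\ov K|K)$ acts on $H^1(X_{\ov K},\Z_p)$ as a scalar $c\not\equiv 1 \bmod p$;

(ii) $X$ has good reduction at a place above $p$, and the geometric special fibre carries exact regular differentials $\omega,\omega'$ with $\{\omega,\omega'\}\neq 0$.

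Then the Ceresa cycle of $X_{\ov K}$ has infinite order modulo algebraic equivalence.
\end{theo}

The plan of detecting a cycle by reduction, and excluding torsion by Galois action, is that of Bloch \cite{bloch84}; see \cite{els} for a recent algorithmic version. Reduction modulo $p$ was used to obstruct divisibility by $p$ itself by Bloch and Esnault \cite{be}, in the ordinary case. Our invariant lives on non-ordinary fibres. Its advantage is that for Fermat quotients it can be made to reduce to a single binomial coefficient.

We prove Theorem \ref{crit} in Section 2. In Section 3 we reduce Theorem \ref{main} to a statement about finite subgroups of $(\Q/\Z)^2$, which is established in Sections 4 and 5. A finite number of groups need individual treatment; the data for them, which can be checked by hand, are in the appendix. The last section extends the result to the higher Ceresa cycles.

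\section{Proof of Theorem \ref{crit}}

Over an algebraically closed field the algebraically trivial classes form a divisible subgroup of the Chow group, since they are generated by images of Jacobians. We therefore begin by constructing an obstruction to divisibility by $p$.

Let $k$ be an algebraically closed field of characteristic $p$. We recall the properties of the Cartier operator $\car$ on differential forms of top degree on a smooth $k$-variety (see \cite{katz}, \S 7). It is additive, kills exact forms, and satisfies $\car(h^p\theta)=h\,\car(\theta)$. It preserves forms with a simple pole along a smooth divisor, and commutes with their residues. On curves it commutes with pullback, its kernel on the sheaf $\Omega^1$ is $d\calo$, and
\begin{equation}\label{cartier}
\car\Bigl(\sum_n a_nt^{n-1}dt\Bigr)=\sum_n a_{pn}^{1/p}\,t^{n-1}dt.
\end{equation}

For a smooth $k$-variety $V$ put $\calq_V=\Omega^1_V/d\calo_V$. This sheaf is contravariant in $V$, and it is coherent for the $\calo_V$-module structure $h\cdot\theta=h^p\theta$. If $Y$ is a smooth projective connected curve and $\xi\in H^1(Y,\calq_Y)$, we set
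$$\int_Y\xi=\Tr(\car\xi)\in k,$$
where $\Tr:H^1(Y,\Omega^1_Y)\to k$ is the trace map. For a finite morphism $\varphi:Y'\to Y$ of such curves we have
\begin{equation}\label{degree}
\int_{Y'}\varphi^*\xi=\deg\varphi\int_Y\xi,
\end{equation}
because $\Tr\circ\,\varphi^*=\deg\varphi\cdot\Tr$.

Now let $V$ be smooth and projective, and $\xi\in H^1(V,\calq_V)$. Integrating $\xi$ over the normalizations of the curves in $V$ defines a homomorphism $I_\xi$ from the group of 1-cycles on $V$ to $k$.

\begin{prop}\label{pairing}
The map $I_\xi$ factors through $CH_1(V)/p$.
\end{prop}

\begin{proof}
As $pk=0$, we only have to show that $I_\xi$ kills cycles rationally equivalent to zero. By (\ref{degree}) the construction is compatible with pushforward. Using resolution of singularities for surfaces and for curves on them, we may thus assume that $V$ is a smooth surface, and that the cycle is ${\rm div}(f)=\sum n_mD_m$ with each $D_m$ smooth.

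Choose an affine open covering $(U_i)$ of $V$ on which all $D_m$ are principal. The class $\xi$ is represented by forms $\xi_{ij}\in\Omega^1(U_i\cap U_j)$ such that $\xi_{jl}-\xi_{il}+\xi_{ij}$ is exact. Let $D$ be one of the $D_m$, with local equations $u_i$, and consider the residue sequence
$$0\to\Omega^2_V\to\Omega^2_V(D)\to\Omega^1_D\to 0.$$
The cochain $\car(\xi_{ij}\wedge\dlog u_j)$ of the middle term lifts the cocycle $\car(\xi_{ij}|_D)$. The product of an exact form with $\dlog u_l$ is exact, so the coboundary of this cochain is
\begin{equation}\label{cocycle}
\car\bigl(\xi_{ij}\wedge\dlog(u_j/u_l)\bigr).
\end{equation}
The connecting map $H^1(D,\Omega^1_D)\to H^2(V,\Omega^2_V)$ commutes with traces up to a universal sign. Hence $I_\xi(D)$ is, up to that sign, the trace of the class of (\ref{cocycle}).

Write $u_{m,i}$ for the local equations of $D_m$. Then $\prod_m u_{m,i}^{n_m}=fw_i$ with $w_i$ a unit on $U_i$. The sum of the cocycles (\ref{cocycle}) with multiplicities $n_m$ is therefore $\car(\xi_{ij}\wedge\dlog(w_j/w_l))$. By the same computation, this is the coboundary of $\car(\xi_{ij}\wedge\dlog w_j)$, which is a cochain of $\Omega^2_V$. So its trace is zero.
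\end{proof}

We apply this to the modified diagonal of Gross and Schoen \cite{gs}. Let $(Y,e)$ be a pointed curve. For a nonempty subset $S\subset\{1,2,3\}$, let $\delta_S:Y\to Y^3$ be the map whose $i$-th component is the identity for $i\in S$ and the constant $e$ otherwise. One sets
$$\Delta_e=\sum_S(-1)^{3-|S|}\,\delta_{S*}[Y]\in CH_1(Y^3).$$

\begin{cor}\label{nondiv}
Let $Y$ be a smooth projective connected curve over $k$ carrying exact regular differentials $\omega,\omega'$ with $\{\omega,\omega'\}\neq 0$. Then $\Delta_e$ is not divisible by $p$ in $CH_1(Y^3)$, for any $e\in Y(k)$.
\end{cor}

\begin{proof}
Let $\theta,\theta'$ be locally exact 1-forms on a smooth variety $V$, and write locally $\theta=df$, $\theta'=df'$. The function $f$ is unique up to adding a $p$-th power $h^p$, and $h^p\theta'=d(h^pf')$. So the forms $f\theta'$ glue to a section $[\theta,\theta']\in H^0(V,\calq_V)$. It is compatible with pullback, and vanishes if $\theta$ or $\theta'$ does.

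The forms $\omega,\omega'$ are killed by $\car$, hence locally exact. Thus $\{\omega,\omega'\}=\car[\omega,\omega']$ is indeed a well-defined regular differential. By Serre duality there is $\chi\in H^1(Y,\calo_Y)$ with $\Tr(\chi\cup\{\omega,\omega'\})\neq 0$. Using the module structure of $\calq$, form the class
$$\xi=\pr_1^*\chi\cup[\pr_2^*\omega,\pr_3^*\omega']\in H^1(Y^3,\calq_{Y^3}).$$
If some component of $\delta_S$ is constant, then $\delta_S^*\xi=0$. It follows that $I_\xi(\Delta_e)=\Tr(\chi\cup\{\omega,\omega'\})\neq 0$, and Proposition \ref{pairing} applies.
\end{proof}

To pass to characteristic 0 we need the following consequence of the Merkurjev--Suslin theorem. Here $A\{p\}$ denotes the $p$-primary torsion subgroup of an abelian group $A$.

\begin{fact}[\cite{bloch79}, \S 2 and \cite{ms}, \S 18]\label{blochmap}
For a smooth projective variety $V$ over a field $K$ of characteristic $0$, Bloch's map
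$$CH^2(V_{\ov K})\{p\}\to H^3(V_{\ov K},\Q_p/\Z_p(2))$$
is a Galois-equivariant injection.
\end{fact}

\begin{proof}[Proof of Theorem \ref{crit}]
Put $V=X^3_{\ov K}$, and let $A$ be the quotient of $CH^2(V)=CH_1(V)$ by algebraic equivalence. We first show that $\Delta_e$ has infinite order in $A$.

By the cup product, $\sigma$ acts on $H^2(X_{\ov K},\Z_p)=\Z_p(-1)$ as $c^2$. By the K\"unneth formula, the cohomology of $V$ is torsion-free and $\sigma$ acts on $H^3(V,\Z_p)$ as $c^3$. So it acts on $H^3(V,\Q_p/\Z_p(2))$ as $c^{-1}$, and by Fact \ref{blochmap} the same holds for $CH^2(V)\{p\}$. This group surjects onto $A\{p\}$, because the kernel of $CH^2(V)\to A$ is divisible. As $c\not\equiv 1\bmod p$, no nonzero element of $A\{p\}$ is fixed by $\sigma$.

Suppose that $\Delta_e$ is torsion in $A$. Its $p$-primary component is fixed by $\sigma$, hence zero. Therefore $\Delta_e$ is divisible by $p$ in $A$, and also in $CH^2(V)$, again by divisibility of the kernel. This divisibility holds over a finite extension of $K$. Applying the specialization homomorphism (\cite{fulton}, \S 20.3) at a place above the one in $(ii)$, we contradict Corollary \ref{nondiv}.

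It remains to recall the well-known passage from $\Delta_e$ to the Ceresa cycle. Let $P\in CH^1(J\times X)$ be the class of the Poincar\'e bundle trivialized along $J\times\{e\}$, and let $P_1,P_2,P_3$ be its pullbacks to $J\times X^3$. The homomorphism
$$\Phi:CH_1(J)\to CH_1(X^3),\qquad z\mapsto \pr_{X^3*}(\pr_J^*z\cdot P_1P_2P_3)$$
respects algebraic equivalence. Since $([n]\times{\rm id})^*P=nP$, it satisfies
\begin{equation}\label{weight}
\Phi\circ[n]_*=n^3\Phi .
\end{equation}
Use coordinates $x_0,\dots,x_3$ on $X\times X^3$. Let $E_i$ be the divisor $x_i=e$, and $G_i$ the divisor $x_0=x_i$. The pullback of $P_i$ by $\iota\times{\rm id}$ is $G_i-E_i-E_0$. As $E_0^2=E_0(G_i-E_i)=0$, we obtain
$$\Phi(\iota_*[X])=\pr_{X^3*}\prod_{i=1}^3(G_i-E_i)=\Delta_e .$$
By (\ref{weight}) we then have $\Phi(\kappa_e(X))=2\Delta_e$, and the theorem follows.
\end{proof}

\section{The case of Fermat quotients}

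Fermat quotients are defined over $\ov\Q$, and algebraic triviality of a cycle is unaffected by the extension from $\ov\Q$ to $\C$ (\cite{lash}, Lemma 2.1). So we work over $\ov\Q$. Put
$$T=\{(\alpha_1,\alpha_2,\alpha_3)\in(\Q/\Z)^3:\ \alpha_1+\alpha_2+\alpha_3=0\}.$$
For a finite subgroup $\Lambda\subset T$, let $X_\Lambda$ be the smooth projective curve whose function field is generated over $\ov\Q(t)$ by the radicals $t^{\alpha_1}(1-t)^{\alpha_2}$ with $\alpha\in\Lambda$. By Kummer theory these are exactly the Fermat quotients. The $N$-torsion subgroup $T[N]$ gives $F_N$, with $t=x^N$.

Permuting the three coordinates permutes the points $0,1,\infty$, and does not change the isomorphism class of $X_\Lambda$. An inclusion $\Lambda'\subset\Lambda$ gives a finite map $X_\Lambda\to X_{\Lambda'}$. Modulo algebraic equivalence, the induced map of Jacobians sends the Ceresa cycle of $X_\Lambda$ to a nonzero multiple of that of $X_{\Lambda'}$. So infinite order passes from $\Lambda'$ to $\Lambda$.

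Let $v,v'$ be triples of positive rational numbers, each with sum 1; we also view them as elements of $T$. Write $\lceil\ \rceil$ for rounding up coordinatewise. We call $(v,v')$ a \emph{good pair} if there is an odd prime $p$, dividing none of the denominators, such that
\begin{itemize}
\item each of the triples $\lceil pv\rceil$ and $\lceil pv'\rceil$ has sum $p+1$;
\item every coordinate of $\lceil pv\rceil+\lceil pv'\rceil$ is at most $p$;
\item some coordinate of $\lceil pv\rceil$ or of $\lceil pv'\rceil$ equals 1.
\end{itemize}

\begin{prop}\label{good}
If $\Lambda$ contains a good pair, then the Ceresa cycle of $X_\Lambda$ has infinite order modulo algebraic equivalence.
\end{prop}

\begin{proof}
We may assume that $v$ and $v'$ generate $\Lambda$, so that its exponent $N\geq 3$ is prime to $p$. By symmetry we may also assume
$$\lceil pv\rceil=(A,1,C),\qquad \lceil pv'\rceil=(A',B',C').$$
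Write $X_\Lambda=F_N/H$ over $K=\Q(\mu_N)$. This curve has a $K$-point, the image of $(1,0)$. At places prime to $N$ it has good reduction, with special fibre the corresponding quotient by $H$. We check the two conditions of Theorem \ref{crit}.

$(i)$ Choose a prime $\ell$ with $\ell\equiv-1\bmod N$ and $\ell\equiv 1\bmod p$. The residue field of $K$ at a place above $\ell$ is $\F_{\ell^2}$. Over this field the reduction of $X_\Lambda$ is dominated by the Hermitian curve $F_{\ell+1}$, which has genus $\ell(\ell-1)/2$ and $\ell^3+1$ points. It thus attains the Weil bound, so all its Frobenius eigenvalues equal $-\ell$. Since Frobenius is semisimple on $H^1$, a geometric Frobenius element acts on $H^1(X_{\Lambda,\ov K},\Z_p)$ as the scalar $-\ell\equiv-1\bmod p$.

$(ii)$ No coordinate of $pv$ is an integer. Hence $(a,b,c)=N(\lceil pv\rceil-pv)$ is a triple of positive integers with sum $N$, and $(a,b,c)/N\in\Lambda$. On $F_N$ in characteristic $p$, consider
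$$\omega=x^ay^b\,\frac{dt}{t(1-t)} .$$
This form has orders $a-1,b-1,c-1$ above $0,1,\infty$ and no poles elsewhere. It is $H$-invariant, so it descends to a regular differential on the tame quotient $F_N/H$. Define $\omega'$ in the same way from $v'$.

With $h=x^{-Nv_1}y^{-Nv_2}$, and $h'$ defined likewise, we have
$$\omega=h^p\,t^{A-1}dt,\qquad \omega'=h'^{\,p}\,t^{A'-1}(1-t)^{B'-1}dt .$$
The two polynomials in $t$ have degree at most $p-2$, so both forms are exact. A primitive of $\omega$ is $h^pt^A/A$, whence
$$\{\omega,\omega'\}=A^{-1}hh'\ \car\bigl(t^{A+A'-1}(1-t)^{B'-1}dt\bigr).$$
The coefficient of $t^{p-1}$ in the last polynomial is
$$\pm\binom{B'-1}{p-A-A'} .$$
The inequalities $A+A'\leq p$ and $C+C'\leq p$ say precisely that $0\leq p-A-A'\leq B'-1$. As $B'-1<p$, the coefficient is nonzero modulo $p$. Since $F_N$ is separable over the $t$-line, (\ref{cartier}) gives $\{\omega,\omega'\}\neq 0$.

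Finally, $\{\omega,\omega\}=\car(d(f^2/2))=0$, so $\omega$ and $\omega'$ are linearly independent and the genus is at least 2.
\end{proof}

\begin{rema}
The pair $(2,1,1)/4$, $(1,1,2)/4$ is good for $p=3$, and the identity $\Phi(\kappa_e)=2\Delta_e$ holds in any characteristic. So Corollary \ref{nondiv} also shows that the Ceresa cycle of $F_4$ is algebraically nontrivial over $\ov\F_3$, where the Jacobian is supersingular. This agrees with the theorem of Gordon and Joshi \cite{gj} that such Griffiths groups are $p$-primary torsion. It is incompatible with the vanishing of the $p$-primary part asserted in \cite{gregory}, Theorem 1.2. Neither paper is used here.
\end{rema}

We now describe the groups that give torsion cycles. For $\{i,j,l\}=\{1,2,3\}$ consider the following subgroups of $T$:
$$L_i=\{\alpha_i=0\},\qquad M_i=\{2\alpha_i=0\},\qquad D_i=\{\alpha_j=\alpha_l\}.$$
Both $L_i$ and $D_i$ are isomorphic to $\Q/\Z$, and we write $L_i(n)$, $D_i(n)$ for their subgroups of order $n$. Note that $D_i(2)=L_i(2)$, that $D(3):=D_i(3)$ does not depend on $i$, and that $M_i$ contains $L_i$, $T[2]$ and $D_i(4)$. Put
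$$S_9=\gen{(1,2,6)/9},\quad S_{12}=L_1(3)+L_2(4),\quad S_{15}=L_1(3)+L_2(5).$$
We call a finite subgroup of $T$ \emph{small} if it is contained in some $M_i$ or $D_i$, or if up to permutation of coordinates it is one of $T[3]$, $S_9$, $S_{12}$, $S_{15}$.

\begin{prop}\label{dicho}
Every finite subgroup of $T$ is small or contains a good pair.
\end{prop}

This will be proved in the next two sections. For the known implication in Theorem \ref{main} we use the following result, which refines one of Qiu and Zhang \cite{qz}.

\begin{fact}[\cite{lash}, criterion (A)]\label{vanish}
If $H^3(J,\Q)^{{\rm Aut}(X)}=0$, then $\kappa_e(X)$ is torsion in $CH_1(J)$ for a suitable $e$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{main}]
The implication $b)\Rightarrow a)$ is clear.

Assume $a)$, and write $X=X_\Lambda$. By Propositions \ref{good} and \ref{dicho} the group $\Lambda$ is small. If $\Lambda\subset M_i$, then $X$ has degree at most 2 over the rational curve $X_{\Lambda\cap L_i}$. If $\Lambda=D_3(n)$, then $X$ is the curve $w^n=t(1-t)$, a double cover of the $w$-line. The group $T[3]$ gives a curve of genus 1. The groups $S_{12}$ and $S_{15}$ give $y^3=1-x^4$ and $y^3=1-x^5$. The curve $y^3=x^4+x$, with $t=-x^3$, corresponds to $\gen{(1,3,5)/9}$, which is $S_9$ up to permutation. This proves $c)$.

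Assume $c)$. If $X$ is hyperelliptic and $e$ is a Weierstrass point, then $\kappa_e(X)=0$. In the other three cases $\Lambda=S_N$ is cyclic of order $N=9$, $12$ or $15$. Under the Galois group of $X\to\mathbf P^1$, the space $H^1(X,\C)$ is a sum of lines indexed by the elements of $\Lambda$ with no zero coordinate. By Fact \ref{vanish} it suffices to see that no three distinct such elements have sum zero.

Identify $\Lambda$ with $\Z/N\Z$. These elements are nonzero modulo 3, so three of them with sum zero are congruent modulo 3. For $N=9$ they would be $n,n+3,n+6$, whose sum is $3n\neq 0$. For $N=12$ or $15$ they would give three distinct nonzero residues modulo 4 or 5 with sum zero, and there are none. This proves $b)$.
\end{proof}

\section{The case of order prime to 3}

\emph{In this section and the next, $\Lambda$ is a counterexample to Proposition \ref{dicho} of minimal order.} Thus $\Lambda$ is not small and contains no good pair, and all its proper subgroups are small. We begin with an inventory.

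\begin{lem}\label{inventory}
Up to permutation of coordinates:

a) the small groups of prime power order $q$, with $q$ odd or $q\leq 8$, are $L_3(q)$, $D_3(q)$ and
$$T[2],\quad T[2]+L_3(4),\quad P_8:=\gen{(1,3,4)/8},\quad T[3],\quad S_9;$$

b) the only groups of order at most $10$ that are not small are the groups $\gen{(1,2,-3)/N}$ with $N=7,8,10$.
\end{lem}

\begin{proof}
Part $a)$ follows from the definition, since $L_3$ has index 2 in $M_3$.

For $b)$, a cyclic group of prime power order $q$ has, after permutation, a generator $(1,b,-1-b)/q$. Running through $b$ for $q\leq 9$ gives only the two non-small groups of orders 7 and 8. The non-cyclic groups of order at most 10 all appear in $a)$. Among the groups of order 6 or 10, those of the form $L_i(\ell)+L_j(2)$ lie in $M_i$, and those of the form $D_i(\ell)+L_i(2)$ lie in $D_i$. This leaves $D_1(5)+L_2(2)=\gen{(1,2,7)/10}$.
\end{proof}

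Assume from now on that $|\Lambda|$ is prime to 3. We look for good pairs with $p=3$. In the real plane $v_1+v_2+v_3=1$, let $\widetilde\Lambda$ be the affine lattice of rational points mapping into $\Lambda$. Consider the open triangles
$$\nabla_i=\{v:\ v_i<2/3,\ \ v_j<1/3\ \text{ for } j\neq i\}\qquad(i=1,2,3).$$
On $\nabla_i$ the triple $\lceil 3v\rceil$ has a 2 in position $i$ and 1 elsewhere. Points of $\widetilde\Lambda$ in two different triangles would form a good pair. Hence \emph{$\widetilde\Lambda$ meets at most one of the $\nabla_i$}. We exploit this by means of the flatness theorem in the plane.

\begin{fact}[Hurkens \cite{hurkens}]
Suppose the interior of a plane convex body contains no point of an affine lattice. Then there is a nonconstant affine function, integral on the lattice, whose values on the body fill an interval of length at most $1+2/\sqrt3$.
\end{fact}

Apply this to a triangle $\nabla_i$ missed by $\widetilde\Lambda$. The lattice contains the standard basis vectors, so the function is $\sum m_jv_j$ with $m_j\in\Z$. The triangle is homothetic to the standard simplex with ratio $-1/3$, so $\max m_j-\min m_j\leq 3+2\sqrt3<7$. Subtracting the median of the $m_j$ and permuting coordinates, we obtain a relation
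\begin{equation}\label{relation}
s\alpha_1=r\alpha_2\ \text{ on }\Lambda,\qquad 0\leq r\leq s,\quad 1\leq r+s\leq 6 .
\end{equation}
Choose the permutation and the relation so that $r+s$ is minimal. Then $\gcd(r,s)$ is prime to 3. As $\Lambda$ is not small, $(r,s)$ is none of $(0,1)$, $(0,2)$, $(1,1)$. Nine possibilities remain.

\medskip\noindent\emph{The five coprime pairs.} Here $\Lambda=\gen{(r,s,-r-s)/N}$ with $N=|\Lambda|$. The table below lists segments contained in the triangles. Each is congruent to $x(r,s,-r-s)$ modulo $\Z^3$, so it meets $\widetilde\Lambda$ whenever the interval for $x$ contains a multiple of $1/N$.
$$
\begin{array}{c|c|c|c|c}
(r,s)&\text{segment}&\text{range of }x&\text{triangle}&\text{exceptions}\\ \hline
(1,2)&(x,\,2x,\,1-3x)&(2/9,1/3)&\nabla_2&\text{none}\\
&(x,\,2x-1,\,2-3x)&(5/9,2/3)&\nabla_1&\\ \hline
(1,3)&(x,\,3x,\,1-4x)&(1/6,2/9)&\nabla_2&13,17\\
&(x,\,3x,\,1-4x)&(1/12,1/9)&\nabla_3&\\
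&(x,\,3x-1,\,2-4x)&(5/12,4/9)&\nabla_1&\\ \hline
(1,4)&(x,\,4x-1,\,2-5x)&(4/15,1/3)&\nabla_3&17\\
&(x,\,4x-2,\,3-5x)&(8/15,7/12)&\nabla_1&\\ \hline
(1,5)&(x,\,5x-1,\,2-6x)&(5/18,1/3)&\nabla_2&11\\
&(x,\,5x-3,\,4-6x)&(11/18,2/3)&\nabla_1&\\ \hline
(2,3)&(2x,\,3x,\,1-5x)&(1/15,1/9)&\nabla_3&11,14,16,17\\
&(2x-1,\,3x-2,\,4-5x)&(11/15,7/9)&\nabla_1&
\end{array}
$$
The last column lists those $N\geq 11$ prime to 3 for which fewer than two of the intervals contain a multiple of $1/N$. All intervals have length at least $1/36$, so only $N<36$ needs inspection.

The two intervals for $(1,2)$ also work for $N=7,8,10$. By Lemma \ref{inventory} $b)$ we therefore have $|\Lambda|\geq 11$, whatever the value of $(r,s)$.

Among the exceptions, $\gen{(1,5,5)/11}$ is small. Furthermore, in $T$ we have
\begin{gather*}
6\cdot\tfrac{(2,3,6)}{11}=\tfrac{(1,7,3)}{11},\qquad
5\cdot\tfrac{(2,3,9)}{14}=\tfrac{(10,1,3)}{14},\qquad
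11\cdot\tfrac{(2,3,11)}{16}=\tfrac{(6,1,9)}{16},\\
13\cdot\tfrac{(1,4,12)}{17}=\tfrac{(13,1,3)}{17},\qquad
10\cdot\tfrac{(2,3,12)}{17}=\tfrac{(3,13,1)}{17}.
\end{gather*}
The first two groups are thus covered by the rows for $(1,3)$. Up to permutation we are left with
$$\gen{(1,3,9)/13},\qquad \gen{(1,9,6)/16},\qquad \gen{(1,3,13)/17},$$
for which the appendix gives good pairs with $p=5$ or $7$.

\medskip\noindent\emph{The pairs $(0,4)$ and $(0,5)$.} After permutation, $\alpha_3$ maps $\Lambda$ onto $\frac1s\Z/\Z$, with kernel $L_3(m)$. As $sm\geq 11$ and $m$ is prime to 3, we have $m\geq 4$. The points $(x,\,1-\frac1s-x,\,\frac1s)$ of $\widetilde\Lambda$ have $x$ running through a coset of $\frac1m\Z$, with denominators prime to 3. Such a point lies in $\nabla_2$ for $x\in(\frac13-\frac1s,\frac13)$, and in $\nabla_1$ for $x\in(\frac23-\frac1s,\frac23)$. The endpoints have denominators divisible by 3, so both intervals are met if $m\geq s$.

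There remains $s=5$, $m=4$. Then $\Lambda=L_3(4)+\Lambda_5$ with $\Lambda_5$ of order 5. If $\Lambda_5=L_j(5)$, then $4\alpha_j=0$ on $\Lambda$. If $\Lambda_5=D_3(5)$, then $2\alpha_1=2\alpha_2$ on $\Lambda$. Both contradict the minimality of $r+s$. If $\Lambda_5$ is $D_1(5)$ or $D_2(5)$, the proper subgroup $L_3(2)+\Lambda_5$ is not small.

\medskip\noindent\emph{The pair $(2,4)$.} Here $|\Lambda|=2m$ with $m\geq 7$. The subgroup on which $2\alpha_1=\alpha_2$ is $\gen{(1,2,-3)/m}$, and we have seen that it contains a good pair.

\medskip\noindent\emph{The pair $(2,2)$.} Here $\Lambda$ contains $D_3(m)$ with index 2, and again $m\geq 7$. The point $(x,x,1-2x)$ lies in $\nabla_3$ for $x\in(\frac16,\frac13)$, so $\widetilde\Lambda$ meets $\nabla_3$.

The point $(x,\,x+\frac12,\,\frac12-2x)$ lies in $\nabla_2$ for $x\in(\frac1{12},\frac16)$. It belongs to $\widetilde\Lambda$ for $x\in\frac j{2m}+\frac1m\Z$, where $j$ is 0 or 1. So $m\leq 11$. If $m$ is odd, then after exchanging the first two coordinates if necessary, $\Lambda$ contains $(0,\frac12,\frac12)$ and $j=0$. If $j=0$, we may take $x=1/m$. If $j=1$ and $m=10$, we may take $x=3/20$. If $j=1$ and $m=8$, then $\Lambda=\gen{(1,9,6)/16}$, which is in the appendix.

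\medskip
Every case is contradictory, so 3 divides $|\Lambda|$.

\section{The case of order divisible by 3}

Now we use $p=5$ to bound the order of $\Lambda$.

\begin{lem}\label{five}
Let $\Gamma\subset T$ be a group of order $3m$ which is not small, with $m$ prime to $5$. Then $\Gamma$ contains a good pair in each of the following cases:

a) $3\alpha_3=0$ on $\Gamma$, and $m\geq 6$;

b) $3\alpha_1=3\alpha_2$ on $\Gamma$, and $m\geq 16$.
\end{lem}

\begin{proof}
$a)$ The point $v=(x,\,\frac23-x,\,\frac13)$ lies in $\Gamma$ when $x=n/3m$, with $n$ in a certain residue class modulo 3. On the three intervals
$$(1/15,\,1/5),\qquad(4/15,\,2/5),\qquad(7/15,\,3/5)$$
the triple $\lceil 5v\rceil$ equals $(1,3,2)$, $(2,2,2)$, $(3,1,2)$ respectively. Points from any two of them form a good pair. The intervals have length $2/15$, which settles $m\geq 8$. For $m=7$ the first two contain the points with $n=2,3,4$ and $n=6,7,8$. For $m=6$ the three contain those with $n=2,3$, with $n=5,6,7$ and with $n=9,10$. In both cases every residue class occurs in two intervals.

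$b)$ For $x\in(3/10,2/5)$ the point $v=(x,x,1-2x)$ has $\lceil 5v\rceil=(2,2,2)$. For $x\in(2/15,1/5)$ the point $v'=(x,\,x+\frac13,\,\frac23-2x)$ has $\lceil 5v'\rceil=(1,3,2)$. In each case the point lies in $\Gamma$ for $x$ in a coset of $\frac1m\Z$, and both intervals are longer than $1/m$.
\end{proof}

\begin{cor}
Either $|\Lambda|\leq 45$, or $|\Lambda|$ is $60$ or $75$.
\end{cor}

\begin{proof}
Suppose first that 15 divides $|\Lambda|$, and take subgroups of index 3 and 5. If one of them lies in no $M_i$ or $D_i$, it has order at most 15, so $|\Lambda|\leq 75$. Otherwise they lie in two of the six groups $M_i$, $D_i$. These two are distinct, because the subgroups generate $\Lambda$. Any two of the six groups meet in a group of order at most 4, so $|\Lambda|\leq 60$.

Suppose next that $|\Lambda|>45$ is prime to 5. A subgroup of index 3 has order greater than 15, so after permutation it lies in $D_3$ or $M_3$. The first case is excluded by Lemma \ref{five} $b)$. In the second case $6\alpha_3=0$ on $\Lambda$. The subgroup $\Gamma$ on which $3\alpha_3=0$ has index at most 2. It contains an element with $\alpha_3=1/3$, since $\Lambda\not\subset M_3$. So it has order $3m$ and contains $L_3(m)$, with $m\geq 8$. Such a group is not small, and Lemma \ref{five} $a)$ gives a contradiction.
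\end{proof}

\begin{proof}[End of the proof of Proposition \ref{dicho}]
By Lemma \ref{inventory} $b)$ we have $|\Lambda|\geq 12$. We go through the remaining orders, working up to permutation. Write $\Lambda_\ell$ for the $\ell$-primary part of $\Lambda$. Unless $|\Lambda|=27$, these parts are proper subgroups, so they appear in Lemma \ref{inventory} $a)$. Groups covered by Lemma \ref{five} $a)$ are marked with an asterisk.

\smallskip\noindent\emph{Order $3\ell$ with $\ell=5,7,11,13$.} The small groups are $L_3(3\ell)$, $D_3(3\ell)$ and $S_{15}$. The others are $L_3(3)+D_3(\ell)$, $L_1(3)+D_3(\ell)$ and $D(3)+L_3(5)$, together with $(D(3)+L_3(\ell))^*$ and $(L_1(3)+L_3(\ell))^*$ for $\ell\geq 7$.

\smallskip\noindent\emph{Order $12$.} The groups that are not small are $D(3)+T[2]$, $D(3)+L_3(4)$ and $L_1(3)+D_3(4)$.

\smallskip\noindent\emph{Order $18$.} The small groups are $L_3(9)+L_j(2)$ and $D_3(18)$. The others are $D_3(9)+L_1(2)$, $S_9+L_1(2)$, $S_9+L_2(2)$, $(S_9+L_3(2))^*$ and $(T[3]+L_3(2))^*$.

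\smallskip\noindent\emph{Order $24$.} We may take $\Lambda_2$ to be $D_3(8)$, $L_3(8)$, $P_8$ or $T[2]+L_3(4)$. All four are stable under exchanging the first two coordinates. The last three contain $L_3(4)$ and lie in $M_3$. If $\Lambda_3=D(3)$, the list for order 12 forces $\Lambda_2=D_3(8)$, and $\Lambda$ is small. If $\Lambda_3=L_3(3)$, the only non-small possibility is $L_3(3)+D_3(8)$. If $\Lambda_3=L_1(3)$, then $\Lambda_2$ cannot contain $D_3(4)$, which leaves $L_1(3)+P_8$ and $(L_1(3)+L_3(8))^*$.

\smallskip\noindent\emph{Order $27$.} If $3\Lambda\subset L_3$, then Lemma \ref{five} $a)$ applies. Otherwise $3\Lambda$ is $D(3)$, $D_3(9)$ or $S_9$. The first case gives $T[3]+D_3(9)$, and the second gives $\gen{(1,10,16)/27}$. The third gives $\gen{(1,b,26-b)/27}$ with $b=2,11,20$.

\smallskip\noindent\emph{Orders $30$, $42$, $60$.} The odd part of $\Lambda$ is small of order $3\ell$, with $\ell=5$ or $7$. If it is $L_3(3\ell)$, the small group $\Lambda_2+\Lambda_\ell$ must lie in $M_3$, and then so does $\Lambda$. If it is $D_3(3\ell)$, we find in the same way that $\Lambda\subset D_3$. So the odd part is $S_{15}$, and by minimality $\Lambda=S_{15}+L_j(2)$ with $j=1,2,3$.

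\smallskip\noindent\emph{Order $36$.} By the list for order 18 we may take $\Lambda_3$ to be $D_1(9)$ or $L_1(9)$. In the first case the lists for orders 12 and 18 force $\Lambda_2=D_1(4)$, and $\Lambda$ is small. In the second case $\Lambda_2\not\subset M_1$ while $L_1(3)+\Lambda_2$ is small, so $\Lambda=L_1(9)+L_2(4)$.

\smallskip\noindent\emph{Orders $45$ and $75$.} In a small group of order 15, the group $D(3)$ occurs only with some $D_j(5)$, and $L_i(3)$ only with some $L_j(5)$. In particular $\Lambda_3\neq T[3]$. For order 45 this leaves $D_3(9)+D_1(5)$, $L_1(9)+L_2(5)$, and $S_9+L_j(5)$ with $j=1,2,3$. For order 75 it leaves $L_1(3)+L_3(25)$.

\smallskip
For each candidate without an asterisk the appendix exhibits a good pair. So there is no counterexample.
\end{proof}

\section{Relation with the higher Ceresa cycles}

Let $W_d\subset J$ be the image of the $d$-th symmetric power of $X$, and put $W_d^-=[-1]_*W_d$. The cycles $W_d-W_d^-$ of Fermat curves were studied in \cite{otsubo}. A standard argument extends our result to them.

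Let $A_d(J)$ be the group of $d$-cycles modulo algebraic equivalence, tensored with $\Q$. It is the direct sum of the subspaces $A_d^{(s)}(J)$ on which $[n]_*$ acts as $n^{2d+s}$. Write $\iota_*[X]=\sum_{s\geq 0}z_s$ accordingly, and denote the Pontryagin product by $*$.

\begin{fact}[\cite{beau04}, \cite{beau10}]\label{sl2}
The space $\bigoplus_d A_d(J)$ is a sum of finite-dimensional representations of $\mathfrak{sl}_2$. The subspace $A_d^{(s)}(J)$ has weight $g-2d-s$, and the lowering operator is $z\mapsto z_0*z$.
\end{fact}

\begin{cor}
Let $X$ be a Fermat quotient of genus $g\geq 3$ not listed in Theorem \ref{main} $c)$. Then $W_d-W_d^-$ has infinite order modulo algebraic equivalence for all $1\leq d\leq g-2$.
\end{cor}

\begin{proof}
We have shown that $X$ dominates a curve $X'$ whose modified diagonal has infinite order modulo algebraic equivalence. By (\ref{weight}) that diagonal is the image under $\Phi$ of the component $z_1$ of $X'$. So this component is nonzero, and by pushforward the same holds for the component $z_1$ of $X$.

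As $z_1$ has weight $g-3$, Fact \ref{sl2} gives $z_0^{*(d-1)}*z_1\neq 0$ for $d-1\leq g-3$. Now $d!\,W_d=(\iota_*[X])^{*d}$. Hence the component of $d!\,(W_d-W_d^-)$ in $A_d^{(1)}(J)$ is $2d\,z_0^{*(d-1)}*z_1$, which is nonzero.
\end{proof}

\section{Appendix: The remaining good pairs}

In the columns for $v$ and $v'$, a triple $(a,b,c)$ stands for $(a,b,c)/N$ with $N=a+b+c$. It belongs to $\Lambda$ if and only if $(a,b,c)/q$ does, for each prime power $q$ exactly dividing $N$. This is read off from congruences: $L_i(q)$ requires the $i$-th coordinate to be divisible by $q$, and $D_i(q)$ requires the other two to be congruent modulo $q$. The conditions for $S_9$ and $P_8$ are $b\equiv 2a\bmod 9$ and $b\equiv 3a\bmod 8$.

{\footnotesize
$$
\begin{array}{c|l|c|cc|cc}
|\Lambda|&\Lambda&p&v&v'&\lceil pv\rceil&\lceil pv'\rceil\\ \hline
13&\gen{(1,3,9)/13}&5&(2,6,5)&(6,5,2)&(1,3,2)&(3,2,1)\\
16&\gen{(1,9,6)/16}&5&(1,9,6)&(9,1,6)&(1,3,2)&(3,1,2)\\
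17&\gen{(1,3,13)/17}&7&(2,6,9)&(12,2,3)&(1,3,4)&(5,1,2)\\ \hline
12&D(3)+T[2]&5&(1,1,4)&(1,4,1)&(1,1,4)&(1,4,1)\\
&D(3)+L_3(4)&5&(1,7,4)&(4,4,4)&(1,3,2)&(2,2,2)\\
&L_1(3)+D_3(4)&5&(3,7,2)&(6,2,4)&(2,3,1)&(3,1,2)\\ \hline
15&D(3)+L_3(5)&7&(2,8,5)&(8,2,5)&(1,4,3)&(4,1,3)\\
&L_3(3)+D_3(5)&7&(2,7,6)&(7,2,6)&(1,4,3)&(4,1,3)\\
&L_1(3)+D_3(5)&7&(6,1,8)&(3,8,4)&(3,1,4)&(2,4,2)\\ \hline
18&D_3(9)+L_1(2)&5&(10,1,7)&(6,6,6)&(3,1,2)&(2,2,2)\\
&S_9+L_1(2)&5&(14,1,3)&(2,13,3)&(4,1,1)&(1,4,1)\\
&S_9+L_2(2)&5&(3,6,9)&(5,10,3)&(1,2,3)&(2,3,1)\\ \hline
21&L_3(3)+D_3(7)&5&(4,11,6)&(11,4,6)&(1,3,2)&(3,1,2)\\
&L_1(3)+D_3(7)&5&(3,3,15)&(12,5,4)&(1,1,4)&(3,2,1)\\ \hline
24&L_3(3)+D_3(8)&23&(1,17,6)&(17,1,6)&(1,17,6)&(17,1,6)\\
&L_1(3)+P_8&5&(3,9,12)&(9,11,4)&(1,2,3)&(2,3,1)\\ \hline
27&T[3]+D_3(9)&7&(1,1,7)&(1,7,1)&(1,1,6)&(1,6,1)\\
&\gen{(1,10,16)/27}&5&(1,10,16)&(9,9,9)&(1,2,3)&(2,2,2)\\
&\gen{(1,2,24)/27}&5&(5,10,12)&(8,16,3)&(1,2,3)&(2,3,1)\\
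&\gen{(1,11,15)/27}&5&(10,2,15)&(15,3,9)&(2,1,3)&(3,1,2)\\
&\gen{(1,20,6)/27}&5&(5,19,3)&(7,5,15)&(1,4,1)&(2,1,3)\\ \hline
30&S_{15}+L_1(2)&7&(12,10,8)&(12,15,3)&(3,3,2)&(3,4,1)\\
&S_{15}+L_2(2)&7&(12,10,8)&(3,10,17)&(3,3,2)&(1,3,4)\\
&S_{15}+L_3(2)&7&(12,10,8)&(3,15,12)&(3,3,2)&(1,4,3)\\ \hline
33&L_3(3)+D_3(11)&5&(5,16,12)&(16,5,12)&(1,3,2)&(3,1,2)\\
&L_1(3)+D_3(11)&5&(6,17,10)&(12,12,9)&(1,3,2)&(2,2,2)\\ \hline
36&L_1(9)+L_2(4)&5&(9,20,7)&(18,4,14)&(2,3,1)&(3,1,2)\\ \hline
39&L_3(3)+D_3(13)&5&(7,20,12)&(20,7,12)&(1,3,2)&(3,1,2)\\
&L_1(3)+D_3(13)&5&(6,19,14)&(12,12,15)&(1,3,2)&(2,2,2)\\ \hline
45&D_3(9)+D_1(5)&7&(5,5,35)&(33,6,6)&(1,1,6)&(6,1,1)\\
&L_1(9)+L_2(5)&7&(9,5,31)&(18,15,12)&(2,1,5)&(3,3,2)\\
&S_9+L_1(5)&7&(5,10,30)&(5,28,12)&(1,2,5)&(1,5,2)\\
&S_9+L_2(5)&7&(16,5,24)&(25,5,15)&(3,1,4)&(4,1,3)\\
&S_9+L_3(5)&7&(19,11,15)&(25,5,15)&(3,2,3)&(4,1,3)\\ \hline
75&L_1(3)+L_3(25)&7&(9,41,25)&(21,29,25)&(1,4,3)&(2,3,3)
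\end{array}
$$
}

\end{document}
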